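\documentclass[12pt]{amsart}
\usepackage{amssymb,amsthm}
\usepackage{a4wide}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\ii}{{\mathbf i}}
\newcommand{\F}{{\mathcal F}}
\newcommand{\D}{{\mathcal D}}
\newcommand{\N}{{\mathcal N}}
\newcommand{\av}[1]{\langle #1 \rangle}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}

\begin{document}

\title[Rescaling limits]
{The rescaling limits of expanding $T^2$-symmetric vacuum spacetimes}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We show that every expanding $T^2$-symmetric vacuum spacetime on $T^3$ has a
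unique type-III rescaling limit on the universal cover, and we find the limit.
There is no assumption of smallness or polarization. An inhomogeneous solution
with nonzero twist converges to one of two explicit nonvacuum spacetimes,
according to whether a conserved quantity vanishes. We also prove future causal
geodesic completeness.
\end{abstract}

\maketitle

\section{Introduction} \label{sec1}

This paper is about what an expanding vacuum spacetime $(M,g)$ looks like at
late times, when lengths are measured in units of its age. To formulate this,
take points $p_i$ that go to future infinity, let $d(p_i)$ be the proper time
from a fixed Cauchy hypersurface to $p_i$, and look for a pointed limit of the
metrics $d(p_i)^{-2} g$ on the universal cover. Such a limit is called a
type-III rescaling limit \cite{Anderson (2001),Lott (2018)}. If the convergence
is only $C^0$ then the limit can fail to be Ricci-flat, a phenomenon known as
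backreaction \cite{Burnett (1989),Green-Wald (2011)}.

We consider spacetimes with spatial slices $T^3$ and an isometric $T^2$-action.
They have a twist constant $K$, which vanishes in the Gowdy case, and a
conserved quantity $B$, which vanishes in the polarized case. A solution is
called pseudo-homogeneous if its dynamical variables depend only on time. The
definitions are in Section \ref{sec2}.

Ringstr\"om found the future asymptotics of Gowdy spacetimes
\cite{Ringstrom (2004)}. For $K \neq 0$, he showed that the pseudo-homogeneous
solutions are unstable \cite{Ringstrom (2015)}. LeFloch and Smulevici obtained
asymptotics and geodesic completeness for polarized solutions with $K \neq 0$
that start near a certain asymptotic regime \cite{LeFloch-Smulevici (2016)}.
Lott deduced that those solutions have a nonvacuum rescaling limit
\cite[Proposition 1.1]{Lott (2018)}. Berger, Isenberg and Layne extended the
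asymptotics of \cite{LeFloch-Smulevici (2016)} to solutions with $B = 0$, still
with a smallness assumption \cite{BIL (2020)}. In the generic case $B \neq 0$
they observed a different attractor numerically \cite{BIL (2020),BIL (2023)}.
To our knowledge, the asymptotics have remained unproved for $B \neq 0$, even
for small data, and for large data even in the polarized case.

We treat all solutions. Define two metrics on $(0,\infty) \times \R^3$ by
\begin{align}
g_0 & = - R^2 dR^2 + R^3 d\theta^2 + R^2 (dy + 2R^{\frac12} d\theta)^2 + dx^2,
\label{g0} \\
g_{1/2} & = - R^{\frac32} dR^2 + R^{\frac52} d\theta^2 +
R^{\frac32} (dy + 2R^{\frac12} d\theta)^2 +
R^{\frac12} (dx + R^{\frac12} dy + R \, d\theta)^2. \label{g1}
\end{align}

\begin{theorem} \label{main}
Let $(M,g)$ be an expanding $T^2$-symmetric vacuum spacetime with spatial slices
$T^3$, and let $(\widetilde{M}, \widetilde{g})$ be its universal cover. Let
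$\{p_i\}_{i=1}^\infty$ be any sequence in $\widetilde{M}$ whose areal times
$R_i$ go to infinity. Then $(\widetilde{M}, d(p_i)^{-2} \widetilde{g}, p_i)$
converges in the pointed $C^0$-topology to a spatially homogeneous self-similar
spacetime, which does not depend on the sequence.

If $g$ is pseudo-homogeneous then the limit is a Kasner spacetime. Otherwise,
the limit is
\begin{enumerate}
\item The flat metric $-du^2 + u^2 d\theta^2 + dx^2 + dy^2$, if $K = 0$,
\item The metric $g_0$, if $K \neq 0$ and $B = 0$, and
\item The metric $g_{1/2}$, if $K \neq 0$ and $B \neq 0$.
\end{enumerate}
In cases (2) and (3), the $C^0$-error on compact sets is $O(R_i^{-1/4})$. The
convergence then holds in the pointed $C^\alpha$-topology for all
$\alpha \in (0,1)$, but not in the pointed $(C^0 \cap H^1)$-topology.
\end{theorem}

Up to normalization, $g_0$ is the limit found in \cite{Lott (2018)}. The metrics
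$g_0$ and $g_{1/2}$ are not homothetic. The Einstein tensor of each is that of
two opposite streams of null dust with positive density; see Proposition
\ref{model}. Hence a solution with $K \neq 0$ exhibits backreaction if and only
if it is not pseudo-homogeneous. A flat limit in case (1) was anticipated in
\cite[Remark 3.11]{Lott (2018)}; we derive it from Ringstr\"om's estimates.

The same analysis answers the question of geodesic completeness, which is listed
as open in \cite[Section 1.4]{LeFloch-LeFloch (2026)}.

\begin{theorem} \label{complete}
Every expanding $T^2$-symmetric vacuum spacetime with spatial slices $T^3$ is
future causally geodesically complete.
\end{theorem}

The main new ingredient is a monotonic quantity $\F$ for solutions with
$K \neq 0$. It is a scale-invariant energy, with a weight that depends on the
twist. We show that $\F$ always decays exponentially in $\log R$, and this
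replaces the smallness assumptions. Once $\F$ is small, four spatial averages
nearly satisfy a system of ordinary differential equations. We give a proper
Lyapunov function for this system, so the averages need not start near an
equilibrium.

Several techniques are borrowed. Corrected energies were used for Gowdy
spacetimes in \cite{Ringstrom (2004)}, where the idea is credited to Moncrief,
and for $K \neq 0$ in
\cite{BIL (2020),LeFloch-Smulevici (2016),Ringstrom (2015)}. The passage to
differential equations for averages is from \cite{LeFloch-Smulevici (2016)} and
\cite{BIL (2020)}; a possible strategy for $B \neq 0$ is outlined in
\cite{BIL (2023)}. Our Lyapunov function is patterned on the monotonic functions
of homogeneous cosmology \cite{Heinzle-Uggla (2010)}.

The paper is organized as follows. Section \ref{sec2} has the definitions, the
field equations and the geometry of the limits. In Section \ref{sec3} we prove
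that $\F$ decays. In Section \ref{sec4} we derive and analyze the averaged
equations. The theorems are proved for $K \neq 0$ in Section \ref{sec5}, and for
$K = 0$ in Section \ref{sec6}. Section \ref{sec7} has some closing remarks.

\section{Rescaling limits and $T^2$-symmetry} \label{sec2}

\subsection{Pointed convergence}

We use the definition of \cite[Section 2.1]{Lott (2018)}. Pointed spacetimes
$(M_i, g_i, p_i)$ converge to $(M_\infty, g_\infty, p_\infty)$ in a given
topology if each compact domain in $M_\infty$ containing $p_\infty$ has
basepoint-preserving embeddings into $M_i$, for large $i$, under which the
pullbacks of $g_i$ converge to $g_\infty$ in that topology. As noted there, a
smooth $(C^0 \cap H^1)$-limit of vacuum metrics is a vacuum metric. This is
because the Christoffel symbols converge in $L^2_{loc}$, so the Ricci tensors
converge as distributions.

\subsection{The field equations} \label{subsec2.2}

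The maximal globally hyperbolic development of nonflat $T^2$-symmetric vacuum
data on $T^3$ is foliated by the level sets of a function $R$, proportional to
the area of the orbits, which goes to infinity in the expanding direction
\cite{BCIM (1997)}. Put $\tau = \log R$. After a real linear change of the orbit
coordinates $(x,y)$, the twist constant of $\partial_x$ vanishes; the one for
$\partial_y$ is denoted by $K$. The metric is
\begin{align} \label{metric}
g = \: & e^{l - V + 4\tau} \left( - d\tau^2 + e^{2(\rho - \tau)} d\theta^2 \right)
+ e^{2\tau - V} (dy + H d\theta)^2 \\
& + e^V \left( dx + G d\theta + Q (dy + H d\theta) \right)^2, \notag
\end{align}
where $l, \rho, V, Q, G$ and $H$ are smooth functions of
$(\tau, \theta) \in [\tau_0, \infty) \times S^1$. By an expanding $T^2$-symmetric
vacuum spacetime we mean a vacuum metric of this form. We let $d(p)$ be the
maximal length of causal curves from $\{\tau = \tau_0\}$ to $p$.

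Put $D = e^{\tau - \rho} \partial_\theta$, $w = \frac12 K^2 e^l$ and
\begin{equation}
X_1 = V_\tau, \quad X_2 = e^{V - \tau} Q_\tau, \quad
Y_1 = DV, \quad Y_2 = e^{V - \tau} DQ.
\end{equation}
We write $X = X_1 + \ii X_2$ and $Y = Y_1 + \ii Y_2$, with $\ii = \sqrt{-1}$,
and
\begin{equation}
J = \tfrac12 (|X|^2 + |Y|^2), \qquad I = X_1 Y_1 + X_2 Y_2.
\end{equation}
The vacuum equations \cite[(2)-(8)]{BIL (2023)}, in which our $l$ is called
$\hat{l}$, are
\begin{align}
& \partial_\tau X_1 = DY_1 - w X_1 + X_2^2 - Y_2^2, \label{X1} \\
& \partial_\tau X_2 = DY_2 + (1 - w) X_2 - X_1 X_2 + Y_1 Y_2, \label{X2} \\
& l_\tau = J - w - 2, \qquad Dl = I, \label{leq} \\
& \rho_\tau = w, \qquad H_\tau = K e^{\rho + l}, \qquad G_\tau = - Q H_\tau.
\label{rhoeq}
\end{align}
Since $[\partial_\tau, D] = (1-w)D$, we also have
\begin{equation} \label{Yeq}
\partial_\tau Y_1 = DX_1 + (1-w) Y_1, \qquad
\partial_\tau Y_2 = DX_2 - w Y_2 + X_1 Y_2 - X_2 Y_1.
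\end{equation}
It follows that
\begin{equation} \label{Jeq}
J_\tau = DI + (1 - 2w) J + \sigma, \quad \text{where }
\sigma = \tfrac12 (Y_1^2 + X_2^2 - X_1^2 - Y_2^2).
\end{equation}

We integrate over $S^1$ using $ds = e^{\rho - \tau} d\theta$. Then
$\partial_\tau ds = (w-1) ds$ and $\int D\phi \, ds = 0$ for any $\phi$. By
(\ref{X2}), we have $\partial_\tau (e^V X_2 \, ds) = D(e^V Y_2) \, ds$, so
\begin{equation} \label{B}
B = \int e^V X_2 \, ds
\end{equation}
is constant in time.

A solution is {\em pseudo-homogeneous} if $V$, $Q$ and $l$ are independent of
$\theta$. In this case, use spatial coordinates on $\widetilde{M}$ whose
differentials are the values of $e^\rho d\theta$, $dx + G d\theta$ and
$dy + H d\theta$ at $\tau = \tau_0$. By (\ref{rhoeq}), the metric coefficients
then depend only on $\tau$. Thus $\widetilde{g}$ is a Bianchi I vacuum metric,
and it is not static, so it is part of a Kasner metric. The sum of two Kasner
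exponents is nonnegative, so the orbit area can only become unbounded as the
Kasner time goes to infinity. A Kasner spacetime is future causally geodesically
complete, and is its own rescaling limit \cite[Example 2.3]{Lott (2018)}. This
proves Theorems \ref{main} and \ref{complete} for pseudo-homogeneous solutions.

\subsection{The limit spacetimes}

Throughout the paper $\kappa \in \{0, \frac12\}$, so that $2\kappa^2 = \kappa$.
The metric $g_\kappa$ of (\ref{g0})-(\ref{g1}) is (\ref{metric}) with
\begin{equation} \label{modelcoeff}
l = 0, \quad \rho = \tfrac{\tau}{2}, \quad V = \kappa \tau, \quad
Q = 2\kappa e^{(1-\kappa)\tau}, \quad H = 2 e^{\frac{\tau}{2}}, \quad
G = - 2\kappa e^{(\frac32 - \kappa)\tau}.
\end{equation}
For $c \in \R$, the map
$(\tau, \theta, x, y) \mapsto
(\tau + c, e^{c/2} \theta, e^{(2-\kappa)c} x, e^c y)$
pulls $g_\kappa$ back to $e^{(4-\kappa)c} g_\kappa$. Hence $g_\kappa$ is
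self-similar. Its lapse is $\N = e^{(2 - \kappa/2)\tau}$ and its proper time is
$u = \N/(2 - \kappa/2)$.

\begin{proposition} \label{model}
Put $e^0 = du$ and $e^1 = e^{(3-\kappa)\tau/2} d\theta$. The metric $g_\kappa$
has zero scalar curvature, and
\begin{equation}
\Ric(g_\kappa) = \mu \left( e^0 \otimes e^0 + e^1 \otimes e^1 \right), \qquad
\mu = \frac{5 - \kappa}{(4 - \kappa)^2 u^2}.
\end{equation}
The metrics $g_0$ and $g_{1/2}$ are not homothetic.
\end{proposition}
\begin{proof}
Let $e^2$ and $e^3$ be the $1$-forms whose squares are the last two terms of
(\ref{metric}). Then $\partial_\tau e^a = \sum_{b=1}^3 A_{ab} e^b$, where
\begin{equation*}
A = \begin{pmatrix} \frac{3-\kappa}{2} & 0 & 0 \\
1 & 1 - \frac{\kappa}{2} & 0 \\ 0 & \kappa & \frac{\kappa}{2} \end{pmatrix}.
\end{equation*}
Put $k = \frac12 (A + A^t)$. The slices are flat, with parallel second
fundamental form $\N^{-1} k$. Hence $\Ric_{0a} = 0$ and
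\begin{align*}
\N^2 \Ric_{00} & = (2 - \tfrac{\kappa}{2}) \tr k - |k|^2 = \tfrac{5-\kappa}{4}, \\
\N^2 (\Ric_{ab}) & = (\tr k - 2 + \tfrac{\kappa}{2}) k - [A,k] =
\operatorname{diag} \left( \tfrac{5-\kappa}{4}, 0, 0 \right).
\end{align*}
This gives the Ricci tensor. As $\Ric_{\alpha\beta} \Ric^{\alpha\beta} = 2\mu^2$,
the number $\mu^{-3} g_\kappa(\nabla \mu, \nabla \mu) = -4/(\mu u^2)$ is a
homothety invariant. We have $\mu u^2 = \frac{5}{16}$ for $\kappa = 0$ and
$\mu u^2 = \frac{18}{49}$ for $\kappa = \frac12$.
\end{proof}

\begin{remark}
The arXiv version of \cite{Lott (2018)} states that the Einstein tensor of $g_0$
has only a $00$-component. The calculation above gives an equal $11$-component.
The tensor is therefore trace-free, in line with
\cite{Burnett (1989),Green-Wald (2011)}. We believe that a corrigendum to
\cite{Lott (2018)} was published, although we have not been able to consult it,
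and we claim no priority for this point.
\end{remark}

\section{A monotonic quantity} \label{sec3}

In Sections \ref{sec3}-\ref{sec5} we assume that $K \neq 0$, so $w > 0$. A prime
denotes $d/d\tau$. The constants $c, C > 0$, and those implicit in $\lesssim$
and $O(\cdot)$, can depend on the solution but not on $(\tau, \theta)$.

Put
\begin{equation}
n = w + 2, \qquad f = \left( \frac{n}{w} \right)^{\frac14}, \qquad
\zeta = \tfrac12 (X^2 - Y^2) + n,
\end{equation}
where $X^2$ and $Y^2$ are complex squares. Define
\begin{equation}
\F = \int f (J + n) \, ds, \qquad \D = \int \frac{f |\zeta|^2}{2n} \, ds.
\end{equation}
We have $|X \pm Y|^2 = 2(J \pm I)$, and so
$\frac14 |X^2 - Y^2|^2 = J^2 - I^2$. This and direct expansion give
\begin{equation} \label{alg}
\re \zeta = n - \sigma, \quad
|\zeta|^2 = J^2 - I^2 - 2n\sigma + n^2, \quad
\re (\zeta \overline{X}) = (J + n) X_1 - I Y_1.
\end{equation}

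\begin{proposition} \label{monotone}
We have
\begin{equation} \label{local}
\partial_\tau \left( f (J+n) \, ds \right) =
\left( D(fI) - \frac{f |\zeta|^2}{2n} \right) ds.
\end{equation}
In particular, $\F' = - \D \le 0$.
\end{proposition}
\begin{proof}
By (\ref{leq}), $n_\tau = w(J - n)$. With (\ref{Jeq}), this gives
$\partial_\tau ((J+n) ds) = (DI + \sigma - n) ds$. As a function of $l$, the
weight satisfies $df/dl = - f/(2n)$. Hence
\begin{equation} \label{feq}
f_\tau = - \frac{f (J - n)}{2n}, \qquad Df = - \frac{fI}{2n}.
\end{equation}
The left-hand side of (\ref{local}) is therefore
\begin{equation*}
\left( D(fI) + \frac{f I^2}{2n} + f (\sigma - n) -
\frac{f (J^2 - n^2)}{2n} \right) ds.
\end{equation*}
Now use (\ref{alg}).
\end{proof}

Write $\osc$ for the oscillation over $S^1$ at a fixed time. Since $f > 1$,
$|I| \le J$ and $|Y_1| \le J + n$, we have
\begin{equation} \label{osc}
\osc l \le \F \lesssim 1, \qquad \osc V \le \F \lesssim 1.
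\end{equation}
In particular, $\max w \lesssim \min w$ and $\max n \lesssim \min n$ on each
slice.

The dissipation $\D$ can vanish locally on a nontrivial solution. An example is
$w = 1$, $X = 0$, $Y = \sqrt{6}$, in which $V$ is not periodic. To get decay we
must use the periodicity of $V$, which enters through (\ref{osc}) and an
integration by parts against $e^{-V}$.

\begin{proposition} \label{decay}
There are $c, C > 0$ so that $\F(\tau) \le C e^{-c\tau}$.
\end{proposition}
\begin{proof}
Define a mean value of $V$ by $V_* = \F^{-1} \int V f (J+n) \, ds$. From
(\ref{local}) and (\ref{alg}),
\begin{equation*}
\F V_*' = \int f \re(\zeta \overline{X}) \, ds -
\int (V - V_*) \frac{f |\zeta|^2}{2n} \, ds.
\end{equation*}
The Cauchy-Schwarz inequality and (\ref{osc}) give
\begin{equation} \label{Vstar}
|V_*'| \lesssim (\max n)^{\frac12} (\D/\F)^{\frac12} + \D.
\end{equation}
Put $Z = e^{V_* - V}$. By (\ref{osc}), it is bounded above and below by positive
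constants. Define
\begin{equation*}
\Gamma_1 = \int Z f X_1 \, ds, \qquad \Gamma_2 = \int (w - f) \, ds.
\end{equation*}
Since $\int f \, ds \le \F/\min n$ and $\int f |X|^2 ds \le 2\F$, we have
\begin{equation} \label{Gammabound}
|\Gamma_1| \lesssim (\min n)^{- \frac12} \F, \qquad |\Gamma_2| \le \F.
\end{equation}

Equation (\ref{X1}) says that
$\partial_\tau (X_1 ds) = (DY_1 - X_1 + X_2^2 - Y_2^2) ds$. Integrating by parts,
and using (\ref{feq}) and (\ref{alg}), we obtain
\begin{align*}
\Gamma_1' - V_*' \Gamma_1
& = \int Z f \left( Y_1^2 + \frac{I Y_1}{2n} - X_1 + X_2^2 - Y_2^2 - X_1^2
- \frac{(J - n) X_1}{2n} \right) ds \\
& = \int Z f \left( 2n - 2 \re \zeta -
\frac{\re(\zeta \overline{X})}{2n} \right) ds.
\end{align*}
Both $\int f |\zeta| \, ds$ and $\int f |\zeta| |X| n^{-1} ds$ are
$O((\D\F)^{1/2})$, by Cauchy-Schwarz. From (\ref{Vstar}) and (\ref{Gammabound}),
we have $|V_*' \Gamma_1| \lesssim (\D\F)^{1/2} + \D$. Thus for some $c_1 > 0$,
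\begin{equation} \label{Gamma1}
\Gamma_1' \ge c_1 \int f n \, ds - C \left( (\D\F)^{\frac12} + \D \right).
\end{equation}

Next, by (\ref{leq}) and (\ref{feq}),
\begin{equation*}
\Gamma_2' = \int \left( \left( w + \frac{f}{2n} \right) J - 3w -
\left( w - \frac12 \right) f \right) ds.
\end{equation*}
Considering $w \le 1$ and $w \ge 1$ separately, one sees that
$w + \frac{f}{2n} \ge \frac{f}{6}$. Hence
\begin{equation} \label{Gamma2}
\Gamma_2' \ge \frac16 \int f J \, ds - 4 \int f n \, ds.
\end{equation}

Put $\Gamma = \Gamma_1 + \frac{c_1}{8} \Gamma_2$. By (\ref{Gammabound}),
(\ref{Gamma1}), (\ref{Gamma2}) and Young's inequality, there are $c_2, C_2 > 0$
with $|\Gamma| \le C_2 \F$ and $\Gamma' \ge c_2 \F - C_2 \D$. Then
$\F - \Gamma/(2C_2)$ lies between $\frac12 \F$ and $\frac32 \F$, and its
derivative is at most $- c_2 \F/(2C_2)$. The proposition follows.
\end{proof}

\section{The averaged equations} \label{sec4}

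\subsection{Spatial averages}

Put $L = \int ds$ and $\av{\phi} = L^{-1} \int \phi \, ds$. Define
\begin{equation}
a = \av{X_1}, \quad b = \av{X_2}, \quad \omega = \av{w}, \quad
\xi = X - \av{X}, \quad m = \tfrac12 \av{|\xi|^2 + |Y|^2}.
\end{equation}
We think of $m$ as the energy density of the gravitational waves. Also put
\begin{equation} \label{nu}
\nu = \av{J + n} = m + \tfrac12 (a^2 + b^2) + \omega + 2.
\end{equation}
We have $L' = (\omega - 1) L$ and
$\av{\phi}' = \av{\phi_\tau + (w - \omega) \phi}$. The inequalities
\begin{equation}
L \nu \le \F \lesssim 1, \qquad
1 + m + \omega + \av{|X|^2} \lesssim \nu
\end{equation}
will be used without comment. Since $\osc l \le L \av{|X||Y|}$, we have
\begin{equation} \label{wosc}
\| w - \omega \|_\infty \lesssim \omega L (\nu m)^{\frac12}
\lesssim \omega \F.
\end{equation}

Write $\xi = \xi_1 + \ii \xi_2$ and $q_{jk} = \av{\xi_j \xi_k - Y_j Y_k}$.
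Averaging (\ref{X1}), (\ref{X2}), (\ref{leq}) and (\ref{Jeq}) gives the exact
equations
\begin{align} \label{exact}
a' & = - \omega a + b^2 + q_{22}, \\
b' & = (1 - a - \omega) b - q_{12}, \notag \\
m' & = (1 - 2\omega) m + \tfrac12 (q_{22} - q_{11}) - a q_{22} + b q_{12}
- \av{(w - \omega) J}, \notag \\
\omega' & = \omega (\nu - 2\omega - 4) + \av{(w - \omega) J}. \notag
\end{align}
Subtracting $\frac12 (a^2 + b^2)$ from $J$ does not change
$\av{(w - \omega) J}$, and
$\av{|J - \frac12 (a^2 + b^2)|} \lesssim (\nu m)^{1/2}$. Hence by (\ref{wosc}),
\begin{equation} \label{wJ}
|\av{(w - \omega) J}| \lesssim \omega \F m.
\end{equation}

In particular, $|m'|$ is bounded by a continuous function of $\tau$ times $m$.
Thus $m$ vanishes either identically or nowhere. If it vanishes identically then
$Y = 0$ and $Dl = 0$, so the solution is pseudo-homogeneous. From now on we
assume that $m > 0$.

\subsection{Removal of the oscillatory terms}

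We do not yet know that $\nu$ is bounded, or that $m$ is bounded away from zero.
For this reason the errors in the equation for $m$ must be proportional to $m$.

\begin{lemma} \label{correct}
There are functions $c_{jk}(\tau)$, for $j,k \in \{1,2\}$, with
$|c_{jk}| \lesssim L m$ and $c_{jk}' = q_{jk} + O(\F m)$.
\end{lemma}
\begin{proof}
Put
\begin{equation} \label{phi}
\phi_1 = V - \av{V}, \qquad \phi_2 = e^{\av{V} - \tau} (Q - \av{Q}),
\end{equation}
and $c_{jk} = \av{\phi_j \xi_k}$. We have $D\phi_1 = Y_1$ and
$D\phi_2 = e^{-\phi_1} Y_2$. Hence
\begin{equation} \label{phibound}
\| \phi_j \|_\infty \lesssim L m^{\frac12}, \qquad
|D\phi_j - Y_j| \lesssim L m^{\frac12} |Y|,
\end{equation}
which gives the bound on $c_{jk}$. Also,
\begin{equation} \label{Vmean}
\av{V}' = a + \av{(w - \omega) \phi_1} = O(\nu^{\frac12}).
\end{equation}

Let $\equiv$ denote equality modulo functions of $\tau$ alone. Then
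$\partial_\tau \phi_1 \equiv \xi_1$ and
\begin{equation*}
\partial_\tau \phi_2 \equiv \xi_2 + (e^{-\phi_1} - 1) X_2 +
(\av{V}' - 1) \phi_2.
\end{equation*}
Thus $\partial_\tau \phi_j \equiv \xi_j + r_j$, with
$\av{r_j^2}^{1/2} \lesssim L (\nu m)^{1/2}$. Similarly,
$\partial_\tau \xi_k \equiv DY_k + \widehat{r}_k$. Here $\widehat{r}_k$ is the
difference between the undifferentiated terms on the right of (\ref{X1}) or
(\ref{X2}), and their value at $(w, X, Y) = (\omega, \av{X}, 0)$. By
(\ref{wosc}),
\begin{equation*}
\av{|\widehat{r}_k|} \lesssim (1 + \omega + \nu^{\frac12}) m^{\frac12} +
\omega L \nu m^{\frac12} \lesssim \nu m^{\frac12}.
\end{equation*}
Since $\av{\phi_j} = \av{\xi_k} = 0$, the omitted functions of $\tau$ do not
contribute to $c_{jk}'$. We get
\begin{equation*}
c_{jk}' = \av{\xi_j \xi_k} - \av{Y_k D\phi_j} + \av{r_j \xi_k} +
\av{\phi_j \widehat{r}_k} + \av{(w - \omega) \phi_j \xi_k}
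= q_{jk} + O(L \nu m). \qedhere
\end{equation*}
\end{proof}

Define corrected averages by
\begin{equation}
\widetilde{a} = a - c_{22}, \qquad
\widetilde{b} = \frac{B}{\int e^V ds}, \qquad
\widetilde{m} = m + \tfrac12 (c_{11} - c_{22}) + a c_{22} - b c_{12}.
\end{equation}
Let $\widetilde{\nu}$ be given by (\ref{nu}) in terms of
$(\widetilde{a}, \widetilde{b}, \widetilde{m}, \omega)$. Note that
$\widetilde{b} = \av{e^{\phi_1} X_2}/\av{e^{\phi_1}}$. By Lemma \ref{correct} and
(\ref{phibound}),
\begin{equation} \label{tilde}
|\widetilde{a} - a| + |\widetilde{b} - b| \lesssim Lm \le \F, \qquad
|\widetilde{m} - m| \lesssim \F m, \qquad
|\widetilde{\nu} - \nu| \lesssim \F \nu.
\end{equation}
By Proposition \ref{decay}, for large $\tau$ the ratios $\widetilde{m}/m$ and
$\widetilde{\nu}/\nu$ are close to one.

\begin{lemma} \label{ODE}
For large $\tau$,
\begin{align} \label{system}
\widetilde{a}' & = - \omega \widetilde{a} + \widetilde{b}^2 +
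O(\F \widetilde{\nu}), &
\widetilde{b}' & = \widetilde{b} \left( 1 - \widetilde{a} - \omega +
O(\F \widetilde{\nu}) \right), \\
\widetilde{m}' & = \widetilde{m} \left( 1 - 2\omega +
O(\F \widetilde{\nu}) \right), &
\omega' & = \omega \left( \widetilde{\nu} - 2\omega - 4 +
O(\F \widetilde{\nu}) \right). \notag
\end{align}
\end{lemma}
\begin{proof}
The equations for $\widetilde{a}$ and $\omega$ follow from (\ref{exact}),
(\ref{wJ}), (\ref{tilde}) and Lemma \ref{correct}. So does the equation for
$\widetilde{m}$, once we note that $|a'| + |b'| \lesssim \nu^{3/2}$ and hence
$|a' c_{22}| + |b' c_{12}| \lesssim \F \nu m$. Finally, $B$ is constant, and
\begin{equation*}
\left( \log \int e^V ds \right)' =
\frac{\av{e^{\phi_1} (X_1 + w - 1)}}{\av{e^{\phi_1}}} =
a + \omega - 1 + O(Lm + \omega \F). \qedhere
\end{equation*}
\end{proof}

\subsection{A Lyapunov function}

Replacing $(x, Q, G)$ by $(-x, -Q, -G)$ if necessary, we can assume that
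$B \ge 0$. Put $\kappa = 0$ if $B = 0$, and $\kappa = \frac12$ if $B > 0$. Then
$\widetilde{b}$ vanishes identically in the first case and is positive in the
second.

\begin{proposition} \label{limit}
We have $L = O(e^{-\tau/2})$, $\F = O(e^{-\tau/2})$ and
\begin{equation}
(a, b, m, \omega) = \left( \kappa, \kappa, \tfrac52 - \kappa^2, \tfrac12 \right)
+ O(e^{-\tau/4}).
\end{equation}
\end{proposition}
\begin{proof}
By (\ref{tilde}), it is enough to prove this for the corrected averages. We drop
the tildes during the proof. Put $v_* = 6 - \kappa^2$,
$m_* = \frac52 - \kappa^2$ and
\begin{equation} \label{v}
v = \nu + 1 - \kappa a =
m + \omega + \tfrac12 b^2 + \tfrac12 (a - \kappa)^2 + \tfrac12 v_*.
\end{equation}
Then $v$ and $\nu$ are comparable. Define
\begin{equation}
\Phi = v_* \log v - m_* \log m - \tfrac12 \log \omega - \kappa^2 \log b,
\end{equation}
where the last term is omitted if $\kappa = 0$. As
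$m_* + \frac12 + \frac12 \kappa^2 = \frac12 v_*$, we can write
\begin{equation*}
\Phi = \frac{v_*}{2} \log v + m_* \log \frac{v}{m} +
\frac12 \log \frac{v}{\omega} + \frac{\kappa^2}{2} \log \frac{v}{b^2}.
\end{equation*}
Each term is bounded below. Therefore an upper bound on $\Phi$ confines
$(a, \log b, \log m, \log \omega)$ to a compact set. Here and below, $\log b$ is
omitted if $\kappa = 0$.

From (\ref{system}), $\nu' = m + b^2 - \omega \nu + O(\F v^2)$. In both cases
$(1 - \kappa) b^2 = \frac12 b^2$, so
\begin{equation} \label{vprime}
v' = v - \tfrac12 v_* - \tfrac12 (a - \kappa)^2 - \omega v + O(\F v^2).
\end{equation}
Using $2\kappa^2 = \kappa$, we also have
\begin{equation*}
m_* (1 - 2\omega) + \tfrac12 (\nu - 2\omega - 4) + \kappa^2 (1 - a - \omega)
= \tfrac12 v - v_* \omega.
\end{equation*}
Combining these gives
\begin{equation} \label{Phiprime}
\Phi' = - \Delta + O(\F v), \qquad \text{where }
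\Delta = \frac{(v - v_*)^2 + v_* (a - \kappa)^2}{2v}.
\end{equation}
If $v \ge 12$ then $\Delta \ge v/8$. Thus $v \le 12 + 8\Delta$, and for large
$\tau$ we get $\Phi' \le - \frac12 \Delta + C\F$. Since $\F$ is integrable,
$\Phi$ is bounded and $\int^\infty \Delta \, d\tau < \infty$.

The trajectory therefore stays in a compact set, and the errors in
(\ref{system}) are $O(\F)$. Any sequence of time translates, going to infinity,
subconverges to a solution of the system without errors on which $\Delta = 0$.
On such a solution $v = v_*$ and $a = \kappa$. Then (\ref{vprime}) gives
$\omega = \frac12$, the equation for $a$ gives $b = \kappa$, and (\ref{v}) gives
$m = m_*$. Hence $(a,b,m,\omega)$ converges to
$(\kappa, \kappa, m_*, \frac12)$.

For the rate, we linearize in the variables $(a, \log b, \log m, \log \omega)$.
For $\kappa = 0$ and $\kappa = \frac12$, respectively, the matrices are
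\begin{equation*}
\begin{pmatrix} -\frac12 & 0 & 0 \\ 0 & 0 & -1 \\ 0 & \frac52 & -\frac12
\end{pmatrix}
\qquad \text{and} \qquad
\begin{pmatrix} -\frac12 & \frac12 & 0 & -\frac14 \\
-1 & 0 & 0 & -\frac12 \\ 0 & 0 & 0 & -1 \\
\frac12 & \frac14 & \frac94 & -\frac12 \end{pmatrix}.
\end{equation*}
With $z = \lambda^2 + \frac12 \lambda$, their characteristic polynomials in
$\lambda$ are $(\lambda + \frac12)(z + \frac52)$ and $z^2 + 3z + \frac98$. The
latter vanishes at $z = - \frac32 \pm \frac34 \sqrt{2}$, both of which are less
than $- \frac{1}{16}$. Thus in each case the eigenvalues are distinct, with real
parts at most $- \frac14$.

Let $\delta(\tau)$ be the distance to the equilibrium, in a norm for which an
eigenbasis is orthonormal. Almost everywhere,
\begin{equation} \label{delta}
\delta' \le \left( - \tfrac14 + C\delta \right) \delta + C\F.
\end{equation}
As $\delta \rightarrow 0$ and $\F$ decays exponentially, $\delta$ decays
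exponentially. Then $L' = (\omega - 1) L$ gives $L = O(e^{-\tau/2})$. By
(\ref{wosc}) the weight $f$ is bounded, so $\F \lesssim L\nu = O(e^{-\tau/2})$.
Since $\delta$ is integrable, Gr\"onwall's inequality in (\ref{delta}) now gives
$\delta = O(e^{-\tau/4})$.
\end{proof}

\section{NonGowdy spacetimes} \label{sec5}

We continue with a solution that has $K \neq 0$ and is not pseudo-homogeneous.

\subsection{Pointwise asymptotics}

By (\ref{Vmean}), (\ref{phibound}) and Proposition \ref{limit}, there is a
constant $V_\infty$ with $V = \kappa\tau + V_\infty + O(e^{-\tau/4})$. We make
two normalizations. First, multiply $g$ by $K^2$, multiply $x, y, G, H$ by $K$,
and add $\log K^2$ to $l$. Second, multiply $g, x, Q, G$ by $e^{V_\infty}$ and
subtract $V_\infty$ from $V$. These preserve the form of the equations, the
functions $w$, $X$ and $Y$, and the rescaled metrics $d(p_i)^{-2} g$. Hence we
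can assume that $K = 1$ and $V_\infty = 0$.

\begin{proposition} \label{pointwise}
Uniformly in $\theta$,
\begin{equation} \label{asymp}
l = O(e^{-\tau/4}), \qquad V = \kappa\tau + O(e^{-\tau/4}), \qquad
e^{V - \tau} Q = 2\kappa + O(e^{-\tau/4}).
\end{equation}
Furthermore, $X$ and $Y$ are uniformly bounded.
\end{proposition}
\begin{proof}
The estimate for $l = \log (2w)$ follows from (\ref{wosc}) and Proposition
\ref{limit}, and the one for $V$ was just shown. In the notation of (\ref{phi}),
\begin{equation*}
\av{Q}' = e^{\tau - \av{V}} \av{e^{-\phi_1} X_2 + (w - \omega) \phi_2}
= e^{(1-\kappa)\tau} \left( \kappa + O(e^{-\tau/4}) \right).
\end{equation*}
We integrate this, noting that $\kappa/(1-\kappa) = 2\kappa$ and
$1 - \kappa > \frac14$. Together with $\phi_2 = O(e^{-\tau/2})$, this proves
(\ref{asymp}).

Put $U_\pm = X \pm Y$ and $\partial_- = \partial_\tau - D$. Equations
(\ref{X1}), (\ref{X2}) and (\ref{Yeq}) give
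\begin{equation} \label{transport}
\partial_- U_+ = \left( \tfrac12 - w \right) U_+ - \tfrac12 \overline{U}_-
- \ii (\im U_-) U_+.
\end{equation}
Put $U_* = \kappa (1 + \ii)$, and define a real-linear map $\Lambda$ by
$\Lambda \eta = - \frac12 \overline{\eta} - \ii (\im \eta) U_*$. Since
$2\kappa^2 = \kappa$, we have $\Lambda U_* = 0$. Then (\ref{transport}) becomes
\begin{equation*}
\partial_- (U_+ - U_*) = \left( \tfrac12 - w \right) U_+
- \ii (\im U_-) (U_+ - U_*) + \Lambda (U_- - U_*).
\end{equation*}
To remove the last term, put
\begin{equation*}
\psi_1 = V - \kappa\tau, \qquad \psi_2 = e^{V - \tau} Q - 2\kappa, \qquad
\psi = \psi_1 + \ii (\psi_2 - 2\kappa \psi_1).
\end{equation*}
These are all $O(e^{-\tau/4})$, and
$\partial_- \psi = U_- - U_* + \ii (\re U_- - 1) \psi_2$. Hence
$\chi = U_+ - U_* - \Lambda \psi$ satisfies
\begin{equation} \label{chi}
\partial_- \chi = - \ii (\im U_-) \chi +
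O \left( e^{-\tau/4} (1 + |\chi| + |U_-|) \right).
\end{equation}
The first term on the right does not affect $|\chi|$.

By (\ref{leq}), $\partial_- l = \frac12 |U_-|^2 - n$. As $l$ and $n$ are bounded,
the integral of $|U_-|^2$ along an integral curve of $\partial_-$, over a
$\tau$-interval of length one, is uniformly bounded. Therefore so is
$\int_{\tau_0}^\infty e^{-\tau/4} |U_-| \, d\tau$ along such a curve. Applying
Gr\"onwall's inequality to (\ref{chi}) shows that $\chi$, and hence $U_+$, is
uniformly bounded. Replacing $\theta$ by $-\theta$ gives the bound on $U_-$.
\end{proof}

In particular, the lapse $\N = e^{(l - V + 4\tau)/2}$ of $g$ equals
$(1 + O(e^{-\tau/4})) e^{(2 - \kappa/2)\tau}$. A causal curve has length at most
$\int \max_\theta \N \, d\tau$, while a $\tau$-coordinate line has length
$\int \N d\tau$. Thus
\begin{equation} \label{dist}
d(p) = \left( 1 + O(e^{-\tau(p)/4}) \right)
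\frac{e^{(2 - \kappa/2)\tau(p)}}{2 - \kappa/2}.
\end{equation}

\subsection{The rescaling limit}

\begin{proof}[Proof of Theorem \ref{main} in cases (2) and (3)]
Put $\tau_i = \tau(p_i)$. Define global coordinates on $\widetilde{M}$,
vanishing at $p_i$, by $\widehat{\tau} = \tau - \tau_i$ and
\begin{align*}
d\widehat{\theta} & = e^{\rho(\tau_i, \theta) - \tau_i} d\theta, \\
d\widehat{x} & = e^{-(2-\kappa)\tau_i}
\left( dx + G(\tau_i, \theta) d\theta \right) + 2\kappa \, d\widehat{\theta}, \\
d\widehat{y} & = e^{-\tau_i}
\left( dy + H(\tau_i, \theta) d\theta \right) - 2 \, d\widehat{\theta}.
\end{align*}
In these coordinates $e^{-(4-\kappa)\tau_i} \widetilde{g}$ again has the form
(\ref{metric}). Three of its coefficient functions are
\begin{equation*}
\widehat{l} = l, \qquad \widehat{V} = V - \kappa \tau_i, \qquad
\widehat{Q} = e^{-(1-\kappa)\tau_i} Q.
\end{equation*}
By (\ref{rhoeq}), the other three are determined by
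\begin{equation} \label{hat}
\partial_{\widehat{\tau}} \widehat{\rho} = \tfrac12 e^{\widehat{l}}, \qquad
\partial_{\widehat{\tau}} \widehat{H} = e^{\widehat{\rho} + \widehat{l}}, \qquad
\partial_{\widehat{\tau}} \widehat{G} =
- \widehat{Q} e^{\widehat{\rho} + \widehat{l}},
\end{equation}
with $(\widehat{\rho}, \widehat{H}, \widehat{G}) = (0, 2, -2\kappa)$ at
$\widehat{\tau} = 0$. The functions (\ref{modelcoeff}) satisfy the same equations
and initial conditions.

Fix a compact $\widehat{\tau}$-interval. By (\ref{asymp}), the functions
$\widehat{l}$, $\widehat{V}$ and $\widehat{Q}$ differ there from their
counterparts in (\ref{modelcoeff}) by $O(e^{-\tau_i/4})$. By (\ref{hat}), so do
$\widehat{\rho}$, $\widehat{H}$ and $\widehat{G}$. Thus
$e^{-(4-\kappa)\tau_i} \widetilde{g}$ converges to $g_\kappa$ in $C^0$, at the
rate $R_i^{-1/4}$. By (\ref{dist}), $d(p_i)^{-2} \widetilde{g}$ converges at the
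same rate to $(2 - \kappa/2)^2 g_\kappa$, which is isometric to $g_\kappa$.

Next,
$\partial_{\widehat{\theta}} = e^{\widehat{\rho} - \widehat{\tau}} D$, and
\begin{equation*}
D\widehat{l} = I, \qquad D\widehat{V} = Y_1, \qquad
D\widehat{Q} = e^{\widehat{\tau} - \widehat{V}} Y_2.
\end{equation*}
The time derivatives of these functions are likewise controlled by $X$, $Y$ and
$w$. By Proposition \ref{pointwise}, $\widehat{l}$, $\widehat{V}$ and
$\widehat{Q}$ are Lipschitz on the given interval, uniformly in $i$. By
(\ref{hat}), so are $\widehat{\rho}$, $\widehat{H}$ and $\widehat{G}$.
Interpolation gives $C^\alpha$-convergence for all $\alpha \in (0,1)$. Since
$\Ric(g_\kappa) \neq 0$, no choice of comparison maps gives
$(C^0 \cap H^1)$-convergence.
\end{proof}

\subsection{Geodesic completeness}

\begin{proof}[Proof of Theorem \ref{complete} when $K \neq 0$]
Consider a future-directed causal geodesic, with momentum covector
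$(-E, p_\theta, p_x, p_y)$ of squared norm $-\epsilon \le 0$. The numbers $p_x$,
$p_y$ and $\epsilon$ are constant. We have $E^2 = \sum_{j=1}^4 \pi_j^2$, where
\begin{align*}
\pi_1 & = e^{\tau - \rho} (p_\theta - G p_x - H p_y), &
\pi_2 & = \N e^{V/2 - \tau} (p_y - Q p_x), \\
\pi_3 & = \N e^{-V/2} p_x, & \pi_4 & = \N \sqrt{\epsilon}.
\end{align*}
Put $S = |\pi_2| + |\pi_3| + |\pi_4|$. By (\ref{asymp}), $S \lesssim \N$.

When parametrized by $\tau$, the geodesic follows the flow of the time-dependent
Hamiltonian $E$. Hence $dE/d\tau$ equals the partial derivative of $E$ with
respect to $\tau$, at fixed $\theta$ and fixed spatial momenta. By
(\ref{rhoeq}),
\begin{equation*}
\partial_\tau \pi_1 = (1 - w) \pi_1 - e^{l/2} \pi_2.
\end{equation*}
By Proposition \ref{pointwise}, $|\partial_\tau \pi_j| \lesssim S$ for
$j \ge 2$. Therefore $dE/d\tau \le E + C\N$. As $\N$ is comparable to
$e^{(2 - \kappa/2)\tau}$ and $2 - \kappa/2 > 1$, it follows that
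$E \lesssim \N$.

The derivative of $\tau$ with respect to the affine parameter is $E/\N^2$, which
is bounded. Thus on a bounded affine interval, the geodesic stays in a compact
subset of the cotangent bundle, and it can be extended.
\end{proof}

\section{Gowdy spacetimes} \label{sec6}

Suppose now that $K = 0$ and that the solution is not pseudo-homogeneous. Then
$\rho$, $G$ and $H$ are independent of $\tau$. After a change of coordinates on
the universal cover, with $t$ a constant multiple of $R$, we have
\begin{equation} \label{gowdy}
\widetilde{g} = t^{-\frac12} e^{\frac{\lambda}{2}} (-dt^2 + d\theta^2) +
t \left( e^P (dx + Q dy)^2 + e^{-P} dy^2 \right).
\end{equation}
The functions $\lambda$, $P$ and $Q$ are $2\pi$-periodic in $\theta$. The vacuum
equations \cite[(2)-(5)]{Ringstrom (2004)} imply that
\begin{equation} \label{lambda}
\lambda_t = t \left( P_t^2 + P_\theta^2 + e^{2P} (Q_t^2 + Q_\theta^2) \right),
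\qquad |\lambda_\theta| \le \lambda_t, \qquad
|\lambda_{tt} - \lambda_{\theta\theta}| \le \frac{\lambda_t}{t}.
\end{equation}
We use the following result, which is contained in Theorems 6 and 8 of the arXiv
version of \cite{Ringstrom (2004)}.

\begin{theorem} \label{ringstrom} \cite{Ringstrom (2004)}
If $(P,Q)$ is not independent of $\theta$ then
$\int_0^{2\pi} \lambda_t \, d\theta$ has a finite positive limit as
$t \rightarrow \infty$, and the spacetime is future causally geodesically
complete.
\end{theorem}

This finishes the proof of Theorem \ref{complete}. It remains to find the
rescaling limit. The function $\lambda$ can oscillate by a definite amount on the
relevant scale, and we absorb the oscillations by changing the null coordinates.

\begin{proof}[Proof of Theorem \ref{main} in case (1)]
Put $t_i = t(p_i)$, and translate so that $\theta$, $x$ and $y$ vanish at $p_i$.
Put $r_\pm = t - t_i \pm \theta$. Define functions $\alpha_\pm$ on $\R$,
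depending on $i$, by $\alpha_\pm(0) = 0$ and
\begin{equation*}
\frac{d\alpha_\pm}{dr}(r) = \tfrac12 (\lambda_t \pm \lambda_\theta)(t_i, \pm r).
\end{equation*}
Then $\lambda(p_i) + \alpha_+(r_+) + \alpha_-(r_-)$ solves the free wave
equation, with the same Cauchy data as $\lambda$ at $t = t_i$. By
(\ref{lambda}), Theorem \ref{ringstrom} and d'Alembert's formula, on bounded sets
in $(r_+, r_-)$ we have
\begin{equation} \label{free}
\lambda = \lambda(p_i) + \alpha_+(r_+) + \alpha_-(r_-) + O(t_i^{-1}).
\end{equation}

The functions $\alpha_\pm$ are nondecreasing, and increase by
$\frac12 \int_0^{2\pi} \lambda_t(t_i, \theta) d\theta$ over each interval of
length $2\pi$. Hence $|\alpha_\pm(r) - \beta_i r| \le C$ for all $r$, where
$\beta_i$ converges to a positive number. Put
\begin{equation*}
W_\pm(r) = \int_{-\infty}^r e^{\alpha_\pm/2}, \qquad
\ell_i^2 = t_i^{-\frac12} e^{\lambda(p_i)/2} W_+(0) W_-(0).
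\end{equation*}
Then $W_\pm$ is a diffeomorphism from $\R$ to $(0,\infty)$, and $W_\pm(r)$ is
comparable to $e^{\beta_i r/2}$ uniformly in $i$ and $r$. Define coordinates
$(u, \vartheta) \in (0,\infty) \times \R$ by
$u e^{\pm \vartheta} = W_\pm(r_\pm)/W_\pm(0)$. Compact sets in $(u, \vartheta)$
correspond to uniformly bounded sets in $(r_+, r_-)$, and conversely. On such
sets, (\ref{free}) gives
\begin{equation} \label{milne}
\ell_i^{-2} t^{-\frac12} e^{\frac{\lambda}{2}} (-dt^2 + d\theta^2) =
(1 + o(1)) (-du^2 + u^2 d\vartheta^2).
\end{equation}

By (\ref{lambda}) and Theorem \ref{ringstrom}, the map $(P,Q)$ into the
hyperbolic plane, with metric $dP^2 + e^{2P} dQ^2$, has energy $O(t^{-1})$ on
each period in $\theta$. By Cauchy-Schwarz, each loop $(P,Q)(t, \cdot)$ has
length $O(t^{-1/2})$, and the $\theta$-average of its speed in $t$ is
$O(t^{-1/2})$. Hence on bounded sets in $(r_+, r_-)$, the map stays within
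distance $O(t_i^{-1/2})$ of its value at $p_i$. Choose linear coordinates
$(\widehat{x}, \widehat{y})$ in which $\ell_i^{-2}$ times the orbit metric at
$p_i$ is standard. Together with (\ref{milne}), we obtain that
$\ell_i^{-2} \widetilde{g}$ converges to
$-du^2 + u^2 d\vartheta^2 + d\widehat{x}^2 + d\widehat{y}^2$, uniformly on
compact sets.

Finally, we show that $d(p_i)/\ell_i \rightarrow 1$. For small $\delta > 0$, the
curve $\vartheta = x = y = 0$, $u \in [\delta, 1]$, has length
$(1 - \delta + o(1)) \ell_i$. This gives the lower bound. For the upper bound,
fix $A > 0$ and take a causal curve from the initial slice to $p_i$. The part
with $t \ge t_i - A$ lies in $\{|\theta| \le A\}$, so by (\ref{milne}) its length
is at most $(1 + o(1)) \ell_i$. By (\ref{lambda}) and Theorem \ref{ringstrom}, we
have $\lambda(t, \theta) \le \lambda(p_i) - c(t_i - t) + C$ for $t \le t_i$. Also
$t_i/t \lesssim 1 + t_i - t$. The rest of the curve therefore has length at most
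\begin{equation*}
C \ell_i \int_A^\infty (1 + r)^{\frac14} e^{-cr/4} \, dr.
\end{equation*}
Letting $i \rightarrow \infty$, and then $A \rightarrow \infty$, finishes the
proof.
\end{proof}

\section{Discussion} \label{sec7}

We have found the type-III rescaling limit of every expanding $T^2$-symmetric
vacuum spacetime on $T^3$. When $K \neq 0$ and the solution is inhomogeneous, the
limit retains just one piece of information about the initial data, namely
whether $B$ vanishes. Both possibilities occur. For example, the constraint
$Dl = I$ is satisfied if $V$, $Q$ and $l$ are initially constant, and then $X$
can be prescribed freely.

The condition $B \neq 0$ is open. In the constraint $Dl = I$, data with
$Q_\theta = 0$ allow arbitrary changes of $X_2$. In particular, any polarized
solution with $K \neq 0$ has arbitrarily small perturbations that are
inhomogeneous and have $B \neq 0$. Thus the limit $g_0$ of \cite{Lott (2018)} is
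unstable within the $T^2$-symmetric class, and $g_{1/2}$ is stable. This confirms
the picture suggested by the simulations in \cite{BIL (2020),BIL (2023)}.

Some questions remain. In the Gowdy case we only proved $C^0$-convergence,
whereas \cite[Remark 3.11]{Lott (2018)} anticipates weak $W^{2,q}$-convergence.
We rescaled by proper time, and have not analyzed the constant mean curvature
foliation. It would also be interesting to know whether Proposition
\ref{monotone} has an analog for spacetimes with only one Killing field.

\end{document}
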